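\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\dd{\mathrm d}
\def\eps{\varepsilon}
\def\cal#1{\mathcal{#1}}
\newcommand{\UU}{\mathfrak U}
\newcommand{\Xa}{X_{\mathrm{app}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Def}{Def}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

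\title[Plane vortex filaments]{Dynamics of plane vortex filaments for the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The motion of a vortex filament by binormal curvature is derived from the incompressible Euler equations for a family of curves with no continuous symmetry. These are Hasimoto's rotating elastic curves, which are periodic plane waves of large amplitude. For each embedded curve of the family, we construct a Lipschitz solution whose vorticity is supported in a tube of radius about $\eps$ and follows the binormal flow. The solution persists for a time independent of $\eps$, during which the filament performs of the order of $|\ln\eps|$ revolutions. No a priori assumption is made on the solution. To our knowledge, this is the first case of the vortex filament conjecture beyond lines, circles and helices for flows with Lipschitz velocity. The proof combines an approximate solution with error $e^{-a/\eps}$ and a stability estimate in which perturbations grow at the rate $1/\eps$, although the velocity gradient is of order $1/\eps^2$.
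\end{abstract}

\maketitle

\section{Introduction}

Our aim is to justify the law of local induction for vortex filaments that are neither straight, nor circular, nor helical. We consider the incompressible Euler equations in $\R^3$,
\begin{equation}\label{eq:Euler}
\partial_t\omega+\curl(\omega\times u)=0,\qquad \curl u=\omega,\qquad \diver u=0 .
\end{equation}
Suppose that $\omega$ is concentrated in a tube of radius $\eps$ around a curve and has flux $2\pi$, and write $L:=|\ln\eps|$ throughout. A formal computation by {\sc L. S. Da Rios} \cite{DaRios} predicts that, in the time $\sigma=Lt/2$, the curve solves the binormal flow
\begin{equation}\label{eq:BF}
\partial_\sigma\gamma=\partial_s\gamma\times\partial_s^2\gamma,
\end{equation}
where $s$ is the arclength. The \emph{vortex filament conjecture}, in the form considered in \cite{DDMW}, asks whether a given embedded solution of \eqref{eq:BF} is the limit as $\eps\to0$ of solutions to \eqref{eq:Euler}.

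Positive answers are known when a symmetry reduces \eqref{eq:Euler} to the transport of a scalar in two dimensions. Straight filaments are treated by {\sc C. Marchioro} and {\sc M. Pulvirenti} \cite{MP}. For rings we refer to {\sc L. E. Fraenkel} \cite{Fraenkel}, to \cite{BCM00,BCM22}, and to the recent works \cite{DHLM,GJZ}. Helices are obtained by {\sc J. D\'avila, M. del Pino, M. Musso} and {\sc J. Wei} \cite{DDMW}, and for general helical data in \cite{DLM}. The lake equations have the same scalar structure, and there the logarithmic self-induction drives vortices along the level lines of the depth. This is proven by {\sc J. Dekeyser} and {\sc J. Van Schaftingen} \cite{DVS} for one vortex, and by {\sc L. E. Hientzsch, C. Lacave} and {\sc E. Miot} \cite{HLM} for several. The latter paper, which is our starting point, recalls that the derivation of \eqref{eq:BF} is open outside such reductions.

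For general curves, {\sc R. L. Jerrard} and {\sc C. Seis} \cite{JS} derive \eqref{eq:BF} under the hypothesis that the vorticity remains concentrated, which is not known to propagate. {\sc M. A. Fontelos} and {\sc L. Vega} \cite{FV} study viscous filaments for short times, and the Gross--Pitaevskii equation is addressed in \cite{DJMW}. The thin knotted vortex tubes of \cite{EP} lie in Beltrami fields, whose vorticity is not confined to the tubes.

Two difficulties appear once the symmetry is dropped. First, the classical local theory, see \cite{MB} and \cite{GSR} for vortex patches, provides solutions for times of order $\eps^2$ at best, whereas \eqref{eq:BF} requires times of order $1/L$. Second, a curved filament is unstable to short waves \cite{WT}. For a ring with a uniform core, {\sc Y. Fukumoto} and {\sc Y. Hattori} \cite{FH} find a growth rate of order $1/\eps$. An approximation that is accurate to any power of $\eps$ should therefore be lost long before the filament has visibly moved.

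\subsection*{Assumptions and main result}

We consider the solutions of \eqref{eq:BF} found by {\sc H. Hasimoto} \cite{Hasimoto}, see also \cite{Kida}. Let $\varphi_0$ be an odd solution of the pendulum equation
\begin{equation}\label{eq:pendulum}
\varphi_0''+\sin\varphi_0=0
\end{equation}
with amplitude $\max\varphi_0\in(0,\pi)$ and period $2P$, so that $\varphi_0(s+P)=-\varphi_0(s)$. The curve
\[
\gamma_0(s)=\Big(-\varphi_0'(s),\,0,\,\int_0^s\cos\varphi_0\Big)
\]
has the unit tangent $(\sin\varphi_0,0,\cos\varphi_0)$, and $\gamma_0'\times\gamma_0''=\varphi_0'e_2=-e_3\times\gamma_0$. If $R_\alpha$ is the rotation of angle $\alpha$ about $e_3$, then
\begin{equation}\label{eq:elastica}
\gamma(\sigma,s):=R_{-\sigma}\gamma_0(s)
\end{equation}
solves \eqref{eq:BF}. It is a plane elastic wave which spins about its axis, and $\gamma_0(s+2P)=\gamma_0(s)+\ell e_3$ for some $\ell$.

\begin{assumption}\label{ass:curve}
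The map $\gamma_0:\R\to\R^3$ is injective.
\end{assumption}

The assumption holds for all amplitudes up to $\pi/2$, which gives graphs over the axis with arbitrarily large slopes. It also holds for a range of larger amplitudes, for which the curve has overhangs. It implies that $\ell\neq0$ and that
\begin{equation}\label{eq:chord}
|\gamma_0(s)-\gamma_0(s')|\geq c_0|s-s'|\quad\text{for some }c_0>0\text{ and all }s,s'\in\R .
\end{equation}

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass:curve}, there are $t_0,\eps_0,C>0$ such that the following holds for $\eps\in(0,\eps_0)$. There is a plane curve $\gamma_\eps$, parametrized by arclength, with $\gamma_\eps(s+2P)=\gamma_\eps(s)+\ell_\eps e_3$ and
\[
|\gamma_\eps(0)-\gamma_0(0)|+\|\gamma_\eps'-\gamma_0'\|_{C^1(\R)}\leq\frac CL .
\]
There is a solution $u_\eps$ of \eqref{eq:Euler} on $[0,t_0]\times\R^3$, which is Lipschitz in $x$, is $\ell_\eps$-periodic in $x_3$ and tends to zero far from the axis, with these properties.
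\begin{enumerate}[(i)]
\item For every $t\in[0,t_0]$, the vorticity $\omega_\eps(t)$ vanishes outside a vortex tube of flux $2\pi$. This tube lies between the neighborhoods of radii $\eps(1\pm C\eps)$ of the curve $R_{-Lt/2}\gamma_\eps$. In the tube, $\eps^2\omega_\eps$ differs by at most $C\eps$ from twice the unit tangent of this curve at the nearest point.
\item For every $\Phi\in C_c(\R^3;\R^3)$, as $\eps\to0$,
\[
\sup_{0\leq\sigma\leq t_0L/2}\bigg|\int_{\R^3}\omega_\eps\Big(\frac{2\sigma}L,x\Big)\cdot\Phi(x)\,\dd x-2\pi\int_\R\partial_s\gamma(\sigma,s)\cdot\Phi(\gamma(\sigma,s))\,\dd s\bigg|\longrightarrow0 .
\]
\item The same conclusions hold if $\omega_\eps(0)$ is replaced by its image, as a two-form, under any diffeomorphism $\Psi$ such that $\Psi-\id$ is $\ell_\eps$-periodic in $x_3$ and $\|\Psi-\id\|_{C^3}\leq e^{-C/\eps}$.
\end{enumerate}
\end{theorem}

Item (ii) is the vortex filament conjecture for the solution \eqref{eq:elastica}. It holds on every bounded interval of the time $\sigma$, and indeed on intervals whose length tends to infinity. During this time the core turns of the order of $\eps^{-2}$ times. The curvature of $\gamma_0$ is not constant, so these flows are not invariant under any one-parameter group of isometries, and no reduction to a scalar transport equation is at hand. Other values of the flux and of the wavelength follow by scaling. In particular, the period can be made equal to $\ell$ if (ii) is only required for bounded $\sigma$.

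\begin{remark}
A solution of \eqref{eq:BF} whose torsion vanishes at all times is an elastic curve. The complete plane elastic curves without self-intersection are the line, the circle and the waves of Assumption~\ref{ass:curve}. Together with the results quoted above, Theorem~\ref{thm:main} thus covers all embedded filaments that remain plane.
\end{remark}

The proof has two parts. The first is a stability estimate. We use a core of almost uniform vorticity, that is, a bent Rankine vortex. Its rotation is rigid up to a strain of order $1/\eps$, while the strain just outside the core is of order $1/\eps^2$. A perturbation that merely displaces the vortex lines is irrotational outside the core, and its kinetic energy only feels the strain inside. For the straight column this energy is conserved: it is Arnold's second variation \cite{AK} in the frame of the core. We turn this observation into the bound $\eps^{-C}e^{Ct/\eps}$ in a norm that controls the nonlinear problem. In view of \cite{FH}, we do not expect that the rate $1/\eps$ can be lowered.

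The second part is an approximate solution whose error $e^{-a/\eps}$ compensates this growth. We look for a filament that is steady in a rotating frame and analytic along its length. The steady equation is resonant with Kelvin waves \cite{Kelvin} at wave numbers of order $1/\eps$. We solve it exactly below these wave numbers, and analyticity makes the remaining modes exponentially small. Such a use of analyticity is familiar from averaging theory \cite{Neishtadt}. The steady equation also degenerates on perturbations that are symmetric about the centerline. Here the plane of the filament is decisive: reflection in this plane reverses the flow and forces the streamlines of the core to close. We borrow this idea from the magnetostatic equilibria of {\sc D. Lortz} \cite{Lortz}, see also \cite{DEG}.

Let us state what is not proven. The conjecture remains open for general curves, and in particular for closed curves other than the circle. Formally, the nonlocal part of the velocity stretches a twisted filament unevenly, and we do not know how to keep the edge of the core in nearly rigid rotation. Moreover, our vorticity has a jump across the boundary of the tube, and the data are prepared with exponential precision.

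The paper is organized as follows. Section~\ref{sec:pre} introduces the Lagrangian formulation. In Section~\ref{sec:red}, Theorem~\ref{thm:main} is deduced from an approximation theorem and a stability theorem. The Biot--Savart law is decomposed in Section~\ref{sec:BS}, and the approximate solution is built in Section~\ref{sec:construction}. Sections~\ref{sec:energy} and \ref{sec:transverse} prove the stability theorem. Appendix~\ref{app} contains a lemma on volume potentials.

\section{Preliminary results: Lagrangian formulation and Biot--Savart law}\label{sec:pre}

From now on lengths are divided by $\eps$ and the time is $\tau=t/\eps^2$. This scaling leaves \eqref{eq:Euler} and the flux unchanged, and the core has radius one. We write $A\lesssim B$ or $A=O(B)$ when $|A|\leq CB$ with $C$ independent of $\eps$ and $\tau$. The parameter $\eps$ is always assumed to be small enough.

\subsection{The equation for the vortex tube}

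Let $D$ be the unit disk and $\cal C=D\times\R$. Points of $\cal C$ are denoted by $(y,z)$, and $\partial_\theta=y^\perp\cdot\nabla_y$ with $y^\perp=(-y_2,y_1)$. We identify planar vectors with horizontal vectors of $\R^3$. A field on $\cal C$ is called \emph{periodic} if it has the period $2P/\eps$ in $z$. We use the uniformly local norms
\[
\|\xi\|_k:=\sup_{h\in\R}\|\xi\|_{H^k(W_h)},\qquad W_h:=D\times(h-1,h+1).
\]
For $k\geq2$ these are algebra norms, and for $k\geq3$ they control the $C^1$ norm.

Let $X:\overline{\cal C}\to\R^3$ be a bi-Lipschitz $C^1$ embedding with Jacobian $J>0$, such that $X(y,z+2P/\eps)-X(y,z)$ is a constant multiple of $e_3$. We associate with it the vorticity
\[
\omega[X]:=\Big(\frac2J\,\partial_zX\Big)\circ X^{-1}\ \text{ in the tube }X(\cal C),\qquad\omega[X]:=0\ \text{ elsewhere}.
\]
As a two-form, $\omega[X]$ is the image of $2\,\dd y_1\wedge\dd y_2$. It is divergence free and has flux $2\pi$. With $G(x)=x(x\cdot x)^{-3/2}$, its velocity is the absolutely convergent integral
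\begin{equation}\label{eq:BS}
u[X](x)=\frac1{2\pi}\int_{\cal C}\partial_zX(y',h)\times G\big(x-X(y',h)\big)\,\dd y'\dd h .
\end{equation}
We set $\UU[X]:=u[X]\circ X$. If
\begin{equation}\label{eq:ODE}
\partial_\tau X=\UU[X],
\end{equation}
then the two-form $\omega[X]$ is transported by $u[X]$, so that \eqref{eq:Euler} holds. This is the particle-trajectory formulation of \cite{MB}, restricted to the tube. The map $\UU$ commutes with rigid motions of $\R^3$ and with rotations of the label $y$. It loses no derivatives, because of the following lemma, which is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:potential}
Let $\cal O\subset\R^3$ be a smooth bounded domain and let $k\geq3$. For real $\Phi$ close to the identity in $H^k(\cal O)$, define
\[
T(\Phi)g:=\int_{\cal O}G\big(\Phi(\cdot)-\Phi(x')\big)g(x')\,\dd x' .
\]
Then $T$ extends to a bounded holomorphic map from a ball of $H^k(\cal O;\C^3)$ centered at the identity to the bounded operators $H^{k-1}(\cal O)\to H^k(\cal O;\C^3)$. Moreover, for real $\Phi$ in this ball, $x\mapsto\int_{\cal O}G(x-\Phi(x'))g(x')\,\dd x'$ is Lipschitz on $\R^3$.
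\end{lemma}

Let $\cal M$ be the quotient of $\R^3$ by the period of the tube, and let $\PP$ be the Leray projection in $L^2(\cal M)$. Thus $\PP\mu=\mu-\nabla p$, where $p$ is single-valued on $\cal M$. Suppose that the tube is displaced by a periodic vector field $w$, and write $u=u[X]$, $\omega=\omega[X]$. The variation of the two-form $\omega$ is minus its Lie derivative, namely the distribution $\curl(w\times\omega)$. The variation of the velocity is divergence free, has this curl and decays far from the axis, so it equals $\PP(w\times\omega)$. Hence the derivative of $\UU$ is
\begin{equation}\label{eq:lin}
D\UU[X](w\circ X)=\big(w\cdot\nabla u+\PP(w\times\omega)\big)\circ X .
\end{equation}

\subsection{Tubes around plane curves}

A function of $z$ is called \emph{antiperiodic} if it changes sign under the shift by $P/\eps$. Such a function has exactly one antiperiodic primitive. Given an antiperiodic $\kappa$, let $\varphi$ and $f=f[\kappa]$ be the antiperiodic solutions of
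\[
\varphi'=\eps\kappa,\qquad f'=\eps\sin\varphi .
\]
We define a curve and its orthonormal frame by
\[
\Gamma(z)=\Big(\frac{f(z)}\eps,\,0,\,\int_0^z\cos\varphi\Big),\qquad
M(z)=\begin{pmatrix}\cos\varphi&0&\sin\varphi\\0&1&0\\-\sin\varphi&0&\cos\varphi\end{pmatrix}.
\]
The curve has the tangent $\Gamma'=Me_3$ and the curvature $\eps\kappa$, and $Me_2=e_2$. For a periodic field $\xi:\cal C\to\R^3$ we set
\[
X_{\kappa,\xi}(y,z):=\Gamma(z)+M(z)\big(y+\xi(y,z)\big),\qquad \cal U(\kappa,\xi):=M^{-1}\,\UU[X_{\kappa,\xi}] .
\]
We measure curvatures with $|\kappa|_k:=\sum_{j\leq k}\sup|\partial_z^j\kappa|$. The elastic curve corresponds to $\kappa_0(z):=\varphi_0'(\eps z)$, and \eqref{eq:pendulum} becomes
\begin{equation}\label{eq:kappa0}
\kappa_0+f[\kappa_0]=0 .
\end{equation}
Note that $\sup|\varphi|\leq\frac P2\sup|\kappa|$. By linearity of $\kappa\mapsto\varphi$, the chord-arc condition \eqref{eq:chord} therefore persists, with half the constant, for all real $\kappa$ uniformly close to $\kappa_0$. The straight Rankine vortex corresponds to $X_{0,0}=\id$, and $\cal U(0,0)=y^\perp$.

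\section{The reduced problem}\label{sec:red}

Theorem~\ref{thm:main} follows from two statements on equation \eqref{eq:ODE}. In the first, $r_0$ is the small radius fixed in Proposition~\ref{prop:BS} below.

\begin{theorem}\label{thm:approx}
There is $a>0$ with the following property. For small $\eps$ there are a real antiperiodic $\kappa_*$ and a real periodic $\xi_*$, with
\[
|\kappa_*-\kappa_0|_8\leq\frac{r_0}2,\qquad|\kappa_*-\kappa_0|_0\lesssim\frac1L,\qquad\|\xi_*\|_8\lesssim\eps,
\]
such that $X_*:=X_{\kappa_*,\xi_*}$ and
\[
\Xa(\tau,y,z):=R_{-\eps^2L\tau/2}\,X_*(R_\tau y,z)
\]
satisfy $\|\UU[\Xa]-\partial_\tau\Xa\|_7\leq e^{-a/\eps}$ for all $\tau$.
\end{theorem}

\begin{theorem}\label{thm:stab}
There is $t_0>0$ with the following property for small $\eps$. If $X^0-X_*$ is periodic and $\|X^0-X_*\|_3\leq e^{-a/\eps}$, then the solution of \eqref{eq:ODE} with initial value $X^0$ exists on $[0,t_0\eps^{-2}]$ and satisfies $\|X-\Xa\|_3\leq e^{-a/(2\eps)}$ there.
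\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main} from Theorems~\ref{thm:approx} and \ref{thm:stab}}

Let $\Gamma_*$ be the curve associated with $\kappa_*$, and set $\gamma_\eps(s):=\eps\Gamma_*(s/\eps)$. The bound on $|\kappa_*-\kappa_0|_0$ gives the stated estimate on $\gamma_\eps-\gamma_0$. Let $X$ solve \eqref{eq:ODE} with $X^0=X_*$, and let $u_\eps(t,x):=\eps^{-1}u[X(t/\eps^2)](x/\eps)$. This solves \eqref{eq:Euler} on $[0,t_0]$. It is Lipschitz in $x$ by Lemma~\ref{lem:potential}, since the distant parts of the tube contribute a smooth field.

After undoing the two rotations in $\Xa$, the map $X$ is within $O(\eps)$ in $C^1$ of the tubular map $\Gamma_*(z)+M(z)y$. The Jacobian of the latter is $1+O(\eps)$ and its $z$-derivative is $\Gamma_*'+O(\eps)$. This proves (i). Next,
\[
\int_{\R^3}\omega_\eps\cdot\Phi\,\dd x=2\eps\int_{\cal C}\partial_zX\cdot\Phi(\eps X)\,\dd y\,\dd z .
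\]
Setting $s=\eps z$ gives (ii), because the functions $\Phi\circ R_\alpha$ are uniformly equicontinuous and supported in a fixed ball. Finally, (iii) follows by taking $X^0=\eps^{-1}\Psi(\eps X_*)$, which is admissible in Theorem~\ref{thm:stab} if $C>a$. \qed

\section{Decomposition of the Biot--Savart law}\label{sec:BS}

As for lake vortices in \cite{HLM}, we split the velocity into a part that spins the core, a logarithmic part that moves it, and a remainder. We need the logarithm up to wavelengths comparable to the core radius, where it is no longer close to $L$. We therefore introduce the convolution in $z$ with kernel and symbol
\begin{equation}\label{eq:Lambda}
K_\eps(h)=\frac{e^{-\eps|h|}-e^{-|h|}}{2|h|},\qquad\Lambda(\nu)=\frac12\ln\frac{1+\nu^2}{\eps^2+\nu^2},
\end{equation}
and we denote it by $\Lambda$. Note that $\Lambda(0)=L$.

Let $A:=D_\xi\cal U(0,0)$ be the linearization at the straight vortex. On fields independent of $z$ it reduces to a planar operator $A_0$. Write $\xi=(\eta,\xi_3)$ with $\eta\in\R^2$. Let $Q\eta$ be the restriction to $D$ of the gradient part, in $L^2(\R^2)$, of $\eta$ extended by zero. In the plane, the divergence free part of $\eta^\perp$ is the rotated gradient part of $\eta$. Hence \eqref{eq:lin} gives
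\begin{equation}\label{eq:A0}
A_0\xi=\big(\eta^\perp-2(Q\eta)^\perp,\ 0\big).
\end{equation}
On general fields, $A_0$ acts on each slice $z=\text{const}$.

\begin{proposition}\label{prop:BS}
There is $r_0>0$ such that the following holds for $k\in\{3,8\}$ and small $\eps$. Let $\cal K$ be the set of complex antiperiodic $\kappa$ whose distance for $|\cdot|_k$ to $0$, or to some real translate of $\kappa_0$, is less than $r_0$.
\begin{enumerate}[(i)]
\item The map $\cal U$ extends holomorphically to $\cal K\times\{\|\xi\|_k<r_0\}$. It commutes with real translations in $z$, and $\|\cal U(\kappa,\xi)\|_k\lesssim1$.
\item If $\kappa\in\cal K$ and $\|\xi\|_k<1/L$, then
\[
\cal U(\kappa,\xi)=\cal U(0,\xi)+\frac\eps2(\Lambda\kappa)e_2+\eps\cal R(\kappa,\xi),\qquad\|\cal R(\kappa,\xi)\|_k\lesssim1 .
\]
\item If the spectrum of $\xi$ in $z$ lies in $[-c,c]$ with $c\leq1/2$, then $\|(A-A_0)\xi\|_k\lesssim c\,|\ln c|\,\|\xi\|_k$, uniformly in $c$.
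\end{enumerate}
\end{proposition}

\begin{proof}
By translation it is enough to work on $W_0$. Since $\cal U$ is unchanged by rigid motions, we may replace $\varphi$ by $\varphi-\varphi(0)$ and assume that $\Gamma(0)=0$ and $M(0)=\mathrm{Id}$. Let $\chi$ be a smooth even cutoff, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. We split \eqref{eq:BS} by inserting $\chi(h)$ and $1-\chi(h)$.

\emph{The near part.} Let $\cal O$ be a smooth domain between $D\times(-5,5)$ and $D\times(-6,6)$. In $H^k(\cal O)$ we have
\begin{equation}\label{eq:local}
X_{0,\xi}=\id+\xi,\qquad X_{\kappa,\xi}-X_{0,\xi}=O(\eps),\qquad M-\mathrm{Id}=O(\eps).
\end{equation}
We apply Lemma~\ref{lem:potential} to the components of $\chi\,\partial_zX$. The near part of $\cal U$ is bounded and holomorphic. By the Cauchy estimates, it changes by $O(\eps)$ when $\kappa$ is replaced by $0$.

\emph{The far part.} It equals $M^{-1}w_{\kappa,\xi}\circ X_{\kappa,\xi}$, where
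\[
w_{\kappa,\xi}(x)=\frac1{2\pi}\int_{\cal C}(1-\chi(h))\,\partial_zX(y',h)\times G\big(x-X(y',h)\big)\,\dd y'\dd h .
\]
Let $x$ range over a small fixed complex neighborhood $\cal W$ of $\overline{W_0}$, and fix a small $r_1>0$. For $3\leq|h|\leq r_1/\eps$ the curve is almost straight. For larger $|h|$, the point $\Gamma(h)$ is within $Cr_0|h|$ of the corresponding point of a real chord-arc curve. So, if $r_0$ is small, every $q$ on the segment from $-\Gamma(h)$ to $x-X(y',h)$ satisfies $\operatorname{Re}(q\cdot q)\gtrsim h^2$. On this segment $\nabla^jG=O(|h|^{-2-j})$.

It follows that $w_{\kappa,\xi}$ is bounded on $\cal W$ and holomorphic in $(x,\kappa,\xi)$. By Taylor expansion in the algebra $H^k(W_0)$, the far part is bounded and holomorphic. The extensions obtained on different windows agree, because they agree for real arguments. This proves (i).

For (ii), we use $\partial_zX=\Gamma'+M\partial_z\xi+O(\eps)$ and write the integrand, without the cutoff, as
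\[
\Gamma'\times G(-\Gamma)+\Gamma'\times\big(G(x-X)-G(-\Gamma)\big)+(M\partial_z\xi)\times G(x-X)+O(\eps h^{-2}).
\]
The second term is $O(|h|^{-3})$ and the third is $O(\|\xi\|_kh^{-2})$. Replacing $\kappa$ by $0$ changes $M(h)$ and $\Gamma(h)/h$ by $O(\eps|h|)$. It therefore changes these two terms by
\[
O\big(\min(\eps h^{-2},|h|^{-3})\big)\quad\text{and}\quad O\big(\|\xi\|_k\min(\eps|h|^{-1},h^{-2})\big).
\]
The integrals of these bounds are $O(\eps)$ and $O(\eps L\|\xi\|_k)=O(\eps)$.

The first term vanishes for $\kappa=0$, and the range $|h|>r_1/\eps$ contributes $O(\eps)$ to its integral. For $|h|\leq r_1/\eps$ we have $\Gamma\cdot\Gamma=h^2(1+O(\eps^2h^2))$ and
\[
-\Gamma'(h)\times\Gamma(h)=e_2\int_0^h\sin\big(\varphi(h)-\varphi(h')\big)\,\dd h'=e_2\Big(\eps\int_0^hh'\kappa(h')\,\dd h'+O(\eps^3h^4)\Big).
\]
The errors contribute $O(\int_0^{r_1/\eps}\eps^3h\,\dd h)=O(\eps)$. By Fubini's theorem, the main term contributes
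\[
\frac\eps2\,e_2\int_{|h'|\leq r_1/\eps}\kappa(h')\Big(|h'|\int_{|h'|}^{r_1/\eps}\frac{1-\chi(h)}{h^3}\,\dd h\Big)\dd h' .
\]
The expression in parentheses is bounded, and equals $\frac1{2|h'|}+O(\eps^2|h'|)$ for $|h'|\geq4$. Extended by zero, it differs from $K_\eps$ by $O(1)$ in $L^1(\R)$. We have shown that
\[
w_{\kappa,\xi}=w_{0,\xi}+\frac\eps2(\Lambda\kappa)(0)\,e_2+O(\eps)\quad\text{on }\cal W .
\]
Since $\|K_\eps'\|_{L^1}\lesssim1$, the function $\Lambda\kappa-(\Lambda\kappa)(0)$ is bounded in $H^k(-1,1)$. Together with \eqref{eq:local} and $M^{-1}e_2=e_2$, this gives (ii).

For (iii), differentiating the two parts at $(0,0)$ yields
\[
\|A\xi\|_{H^k(W_0)}\lesssim\|\xi\|_{H^k(\cal O)}+\int_{|h|\geq3}\|\xi\|_{H^k(W_h)}\frac{\dd h}{h^2}.
\]
Let $\xi^0(y,z):=\xi(y,0)$. Bernstein's inequality gives
\[
\|\xi-\xi^0\|_{H^k(W_h)}\lesssim\min\big(1,c(1+|h|)\big)\|\xi\|_k .
\]
As $A\xi^0=A_0\xi^0$, we have $(A-A_0)\xi=(A-A_0)(\xi-\xi^0)$. The operator $A_0$ is bounded on $H^k(W_0)$, and the claim follows by integration in $h$.
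\end{proof}

\section{Construction of the rotating filament}\label{sec:construction}

In this section we prove Theorem~\ref{thm:approx}. By equivariance it suffices to estimate the error at $\tau=0$. In the frame $M$, the equation $\partial_\tau\Xa=\UU[\Xa]$ reads
\[
y^\perp+\partial_\theta\xi=\cal U(\kappa,\xi)+\frac{\eps L}2f[\kappa]e_2+\frac{\eps^2L}2(M^{-1}e_3)\times(y+\xi).
\]
By Proposition~\ref{prop:BS}, it is equivalent to
\begin{equation}\label{eq:steady}
\cal L\xi=N(\kappa,\xi)+\frac\eps2\big(\Lambda\kappa+Lf[\kappa]\big)e_2,
\end{equation}
where $\cal L:=\partial_\theta-A_0$ and
\[
N(\kappa,\xi):=\big(\cal U(0,\xi)-y^\perp-A_0\xi\big)+\eps\cal R(\kappa,\xi)+\frac{\eps^2L}2(M^{-1}e_3)\times(y+\xi).
\]

\subsection{Symmetries and the equation in a cross-section}

We call a field $\xi$ \emph{even} if $\xi_1,\xi_3$ are even in $y_2$ and $\xi_2$ is odd in $y_2$. We call it \emph{odd} if all three parities are reversed. We impose that $\xi$ is even, that $\kappa(-z)=\kappa(z)$, and that
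\begin{equation}\label{eq:sym}
\xi(y,-z)=(\xi_1,\xi_2,-\xi_3)(y,z),\qquad\xi(-y,z+P/\eps)=(-\xi_1,-\xi_2,\xi_3)(y,z).
\end{equation}
These conditions say that $X_{\kappa,\xi}$ is symmetric under the reflection in $x_2=0$, the reflection in $x_3=0$, and a screw motion of angle $\pi$.

By \eqref{eq:BS}, the first reflection reverses the velocity, while the other two maps preserve it. They act in the same way on the field $e_3\times x$. Consequently $N(\kappa,\xi)$ is odd and satisfies \eqref{eq:sym}. Its mean $\langle N\rangle$ over $D$ is therefore of the form $n(z)e_2$, where $n$ is antiperiodic and $n(-z)=n(z)$.

\begin{lemma}\label{lem:L}
The operator $\cal L$ has a right inverse $\cal L^{-1}$, from odd fields on $D$ with mean zero to even fields, which is bounded on $H^j(D)$ for every $j\geq0$. Acting on slices, it preserves \eqref{eq:sym}.
\end{lemma}

\begin{proof}
A planar field on $D$ has the Hodge decomposition $\eta=\nabla^\perp\alpha+\nabla\beta+H$. Here $\alpha$ and $\beta$ vanish on $\partial D$, and $H$ is the gradient of a harmonic function. The three projections are bounded on $H^j(D)$.

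We have $Q\nabla^\perp\alpha=0$ and $Q\nabla\beta=\nabla\beta$. We also have $QH=H/2$: if $H=\nabla(r^m\cos m\theta)$, the gradient part of its extension by zero has the potential $\frac12\min(r,1/r)^m\cos m\theta$, and similarly for sines. Since $\partial_\theta\nabla\beta-(\nabla\beta)^\perp=\nabla\partial_\theta\beta$, formula \eqref{eq:A0} gives
\[
\cal L(\eta,\xi_3)=\big(\nabla^\perp(\partial_\theta\alpha+2\beta)+\nabla\partial_\theta\beta+\partial_\theta H,\ \partial_\theta\xi_3\big).
\]

On functions with zero angular mean, $\partial_\theta^{-1}g=\frac1{2\pi}\int_0^{2\pi}\vartheta\,g\circ R_\vartheta\,\dd\vartheta$ is bounded on $H^j(D)$ and reverses the parity in $y_2$. Let $F=(\nabla^\perp\alpha'+\nabla\beta'+H',F_3)$ be odd with mean zero. Then $\beta'$ and $F_3$ are odd in $y_2$, so their angular means vanish. The components of $H'$ are harmonic with mean zero, so their angular means vanish too. If $\overline{\alpha'}$ is the angular mean of $\alpha'$, we take
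\[
\beta=\partial_\theta^{-1}\beta'+\tfrac12\overline{\alpha'},\qquad\alpha=\partial_\theta^{-1}(\alpha'-2\beta),\qquad H=\partial_\theta^{-1}H',\qquad\xi_3=\partial_\theta^{-1}F_3 .
\]
This defines an even solution of $\cal L\xi=F$. The formulas commute with the rotation by $\pi$ and with the change of sign of the third component.
\end{proof}

Without the parity, the angular means of $\beta'$ and $F_3$ would be an infinite-dimensional obstruction. This is where we use that the filament is plane.

\subsection{The equation for the curve}

Fix $\rho>0$ so small that $\varphi_0$ is holomorphic near the strip $|\operatorname{Im}s|\leq\rho$ and that $|\kappa_0(\cdot+ih)-\kappa_0|_8\leq r_0/4$ for $|h|\leq\rho/\eps$. For functions holomorphic in $|\operatorname{Im}z|<\rho/\eps$, we set
\[
\tn\kappa:=\sup_{|\operatorname{Im}h|<\rho/\eps}|\kappa(\cdot+h)|_8,\qquad\tn\xi:=\sup_{|\operatorname{Im}h|<\rho/\eps}\|\xi(\cdot+h)\|_8 .
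\]
Suppose that $\tn{\kappa-\kappa_0}\leq r_0/4$ and that $\tn\xi$ is small. Then $h\mapsto\cal U(\kappa(\cdot+h),\xi(\cdot+h))$ is holomorphic and is compatible with real translations. It is therefore the holomorphic extension of $\cal U(\kappa,\xi)$ to the strip. Thus all estimates of Proposition~\ref{prop:BS} hold for $\tn\cdot$.

Let $c\in(0,1/4)$, and let $\Pi$ be the Fourier multiplier in $z$ with symbol $\chi_0(\nu/c)$. Here $\chi_0$ is smooth and even, equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$. The operator $\Pi$ is bounded uniformly in $c$. In the rest of this section, implicit constants do not depend on $c$, provided $\eps$ is small in terms of $c$.

\begin{lemma}\label{lem:mult}
For antiperiodic $g$ and periodic $F$,
\begin{gather}
\tn{\Pi\Lambda^{-1}g}\lesssim\frac{\tn g}{|\ln c|},\qquad\tn{(1-L\Pi\Lambda^{-1})g}\lesssim\frac{\tn{\eps^{-2}g''}}L,\label{eq:mult1}\\
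|\Pi\Lambda^{-1}g|_0\lesssim\frac{\tn g}L,\qquad\|(1-\Pi)F\|_8\leq e^{-\rho c/(4\eps)}\tn F .\label{eq:mult2}
\end{gather}
\end{lemma}

\begin{proof}
The even symbol $m(\nu)=\chi_0(\nu/c)/\Lambda(\nu)$ satisfies
\[
m(\nu)=\int_0^\infty(r-|\nu|)_+\,m''(r)\,\dd r .
\]
The kernel of $(r-|\nu|)_+$ is a Fej\'er kernel with $L^1$ norm $r$. For $0\leq\nu\leq c$ we have $\Lambda(\nu)\gtrsim|\ln(\eps+\nu)|$ and $|\Lambda^{(j)}(\nu)|\lesssim(\eps+\nu)^{-j}$ for $j=1,2$. Hence the kernel of $m$ has $L^1$ norm at most
\[
\int_0^cr|m''(r)|\,\dd r\lesssim\int_0^c\frac{\dd r}{(\eps+r)\ln^2(\eps+r)}+\frac1{|\ln c|}\lesssim\frac1{|\ln c|}.
\]

The frequencies of $g$ are $\nu_j=\pi\eps j/P$ with $j$ odd. For $|j|\leq\eps^{-1/2}$ we have $m(\nu_j)\lesssim1/L$ and $|1-Lm(\nu_j)|\lesssim L^{-1}\ln(1+|j|)$. For the other $j$ we have $|m(\nu_j)|\lesssim1$. Therefore $\sum_jj^{-2}|1-Lm(\nu_j)|\lesssim1/L$. Applying this on each horizontal line, to $g$ and to its derivatives, gives the second bound in \eqref{eq:mult1}.

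Finally, the Fourier coefficients of $g$ and $F$ at the frequency $\nu$ are $O(e^{-\rho|\nu|/\eps})$ times the strip norm. For $F$ they are measured in $H^8(D)$. Summation gives \eqref{eq:mult2}.
\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $\cal D$ be the derivative at $\kappa_0$ of $\kappa\mapsto\kappa+f[\kappa]$. On antiperiodic functions with $\kappa(-z)=\kappa(z)$, it has an inverse that is bounded uniformly in $\eps$, both for $\tn\cdot$ and for $|\cdot|_0$.
\end{lemma}

\begin{proof}
In the variable $s=\eps z$, the operator $\cal D$ does not depend on $\eps$. It is a compact perturbation of the identity for the supremum norm, on the strip as well as on the real line.

Let $\cal D\kappa=0$, and let $\psi$ be the antiperiodic primitive of $\kappa$ in the variable $s$. Then $\psi''+\psi\cos\varphi_0=0$ and $\psi(0)=\psi(P)=0$. Let $\varphi_b$ be the solution of \eqref{eq:pendulum} with initial position $0$ and initial velocity $b$, and let $P(b)$ be its half-period. Then $\psi$ is a multiple of $\partial_b\varphi_b$ at $b=\varphi_0'(0)$. Differentiating $\varphi_b(P(b))=0$ gives $\partial_b\varphi_b(P)=bP'(b)$. This is not zero, since
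\[
P(b)=2\int_0^{\pi/2}\Big(1-\frac{b^2}4\sin^2\vartheta\Big)^{-1/2}\dd\vartheta,\qquad0<|b|<2 .
\]
Hence $\psi=0$, and $\cal D$ is invertible for both supremum norms. The bounds on the $z$-derivatives follow by induction, because $\cal D-1$ gains two derivatives.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

We solve the truncated system
\begin{equation}\label{eq:trunc}
\xi=\Pi\cal L^{-1}\big(N-\langle N\rangle\big),\qquad\Lambda\kappa=-\Pi\Big(Lf[\kappa]+\frac2\eps n\Big),
\end{equation}
where $\langle N\rangle=ne_2$. The second equation can be written as
\begin{equation}\label{eq:curve}
\kappa+f[\kappa]=\Theta(\kappa,\xi):=(1-L\Pi\Lambda^{-1})f[\kappa]-\frac2\eps\Pi\Lambda^{-1}n .
\end{equation}
Let $\cal B$ be the set of pairs $(\kappa,\xi)$ that are real for real $z$ and have the symmetries above, such that $\xi$ has its spectrum in $[-c,c]$ and
\[
\tn{\kappa-\kappa_0}\leq r_2,\qquad\tn\xi\leq C_1\eps .
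\]
The constants $r_2\leq r_0/4$ and $C_1$ are chosen below.

We estimate $N$ by Proposition~\ref{prop:BS} and the Cauchy inequalities. Its first term is $(A-A_0)\xi$ plus a quadratic remainder. The map $\cal R$ is bounded, with Lipschitz constants $O(1)$ in $\kappa$ and $O(L)$ in $\xi$. Let $\triangle$ denote the difference between the values at two points of $\cal B$. For small $\eps$ we obtain
\[
\tn N\lesssim\eps+c|\ln c|\,\tn\xi,\qquad\tn{\triangle N}\lesssim\eps\tn{\triangle\kappa}+c|\ln c|\,\tn{\triangle\xi},
\]
with constants independent of $C_1$ and $r_2$. Since $\eps^{-2}f[\kappa]''=\kappa\cos\varphi$, estimate \eqref{eq:mult1} then gives
\[
\tn\Theta\lesssim\frac1{|\ln c|}+\frac c\eps\tn\xi,\qquad\tn{\triangle\Theta}\lesssim\frac{\tn{\triangle\kappa}}{|\ln c|}+\frac c\eps\tn{\triangle\xi}.
\]

Consider the map $(\kappa,\xi)\mapsto(\tilde\kappa,\tilde\xi)$ defined by
\[
\tilde\kappa=\kappa-\cal D^{-1}\big(\kappa+f[\kappa]-\Theta(\kappa,\xi)\big),\qquad\tilde\xi=\Pi\cal L^{-1}\big(N-\langle N\rangle\big).
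\]
It preserves reality and the symmetries. The second derivative of $\kappa\mapsto f[\kappa]$ is uniformly bounded. So \eqref{eq:kappa0} and Lemmas~\ref{lem:L} and \ref{lem:nondeg} give
\begin{align*}
\tn{\tilde\kappa-\kappa_0}&\lesssim r_2^2+|\ln c|^{-1}+cC_1,&
\tn{\triangle\tilde\kappa}&\lesssim\big(r_2+|\ln c|^{-1}\big)\tn{\triangle\kappa}+c\,\eps^{-1}\tn{\triangle\xi},\\
\eps^{-1}\tn{\tilde\xi}&\lesssim1+c|\ln c|\,C_1,&
\eps^{-1}\tn{\triangle\tilde\xi}&\lesssim\tn{\triangle\kappa}+c|\ln c|\,\eps^{-1}\tn{\triangle\xi}.
\end{align*}
We choose $C_1$ large and $r_2$ small, and then $c$ small. The map sends $\cal B$ to itself and is a contraction for the norm $\tn\kappa+(C_1\eps)^{-1}\tn\xi$. Let $(\kappa_*,\xi_*)$ be its fixed point.

By \eqref{eq:mult1} and \eqref{eq:mult2}, $|\Theta(\kappa_*,\xi_*)|_0\lesssim1/L$. Then \eqref{eq:curve} and Lemma~\ref{lem:nondeg} give
\[
|\kappa_*-\kappa_0|_0\lesssim\frac1L+r_2|\kappa_*-\kappa_0|_0,
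\]
and the last term is absorbed because $r_2$ was chosen small. Finally, \eqref{eq:trunc} shows that the error in \eqref{eq:steady} is
\[
\cal L\xi_*-N-\frac\eps2\big(\Lambda\kappa_*+Lf[\kappa_*]\big)e_2=-(1-\Pi)\Big(N+\frac{\eps L}2f[\kappa_*]e_2\Big).
\]
By \eqref{eq:mult2}, Theorem~\ref{thm:approx} holds with $a=\rho c/5$. \qed

\section{Estimates on the energy}\label{sec:energy}

We turn to Theorem~\ref{thm:stab}. In this section $0\leq\tau\leq\eps^{-2}$ and $\omega=\omega[\Xa(\tau)]$. The $L^2$ norms are taken over one period. The bounds of Theorem~\ref{thm:approx} imply that
\begin{equation}\label{eq:metric}
g:=(\nabla\Xa)^T\nabla\Xa=\mathrm{Id}+O(\eps),\qquad J:=\det\nabla\Xa=1+O(\eps)\qquad\text{in }C^5(\overline{\cal C}).
\end{equation}

A periodic vector field $\zeta$ on $\cal C$ defines the displacement $w=(\nabla\Xa\,\zeta)\circ\Xa^{-1}$ of the tube. We set
\[
\mu[\zeta]:=w\times\omega,\qquad v[\zeta]:=\PP\mu[\zeta],\qquad B\zeta:=(\nabla\Xa)^{-1}\big(v[\zeta]\circ\Xa\big).
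\]
The field $\mu[\zeta]$ is supported in the tube. As a one-form, it has the pull-back
\begin{equation}\label{eq:pull}
\Xa^*\mu[\zeta]=2\,\zeta\times e_3,
\end{equation}
which involves no time-dependent coefficient. We study the linear equation
\begin{equation}\label{eq:linear}
\partial_\tau\zeta=B\zeta+F .
\end{equation}

At each time we use the tubular coordinates $x=R_{-\eps^2L\tau/2}(\Gamma_*(z)+M(z)y)$. They are valid for $|y|\leq r_3/\eps$, with $r_3>0$ fixed, and their Jacobian lies in $[\frac12,2]$. The tube is contained in $\{|y|<2\}$. We first show that the energy of $v[\zeta]$ is located near the core.

\begin{lemma}\label{lem:decay}
If $v=\PP\mu$ and $\mu\in L^2(\cal M)$ is supported in $\{|y|<2\}$, then
\[
\int_{|y|\leq r_3/\eps}(1+|y|)\,|v|^2\,\dd x\lesssim\|v\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Write $v=\mu-\nabla p$, so that $\nabla p=-v$ outside $\{|y|<2\}$. Let $\bar p(z)$ be the mean of $p$ over the annulus $2<|y|<4$. Let $\chi_1(y)$ be a cutoff that equals $1$ for $|y|\leq3$ and vanishes for $|y|\geq4$. Define
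\[
\mu':=v+\nabla\big(\chi_1\bar p+(1-\chi_1)p\big).
\]
Then $\PP\mu'=v$, and $\mu'$ is supported in $\{|y|\leq4\}$. The Poincar\'e inequality on the annulus controls $p-\bar p$, and $\partial_z\bar p$ is a mean of $\partial_zp$. Hence $\|\mu'\|_{L^2}\lesssim\|v\|_{L^2}$.

We extend $\mu'$ periodically to $\R^3$. For $|y|\geq6$ we have $|v(x)|\lesssim\int_{\R^3}|x-x'|^{-3}|\mu'(x')|\,\dd x'$. On the support of $\mu'$, the chord-arc condition gives $|x-x'|\gtrsim|y|+|z-z'|$. By Young's inequality in $z$,
\[
\|v(y,\cdot)\|_{L^2_z}\lesssim|y|^{-2}\|\mu'\|_{L^2}.
\]
Since $|y|^{-3}$ is integrable on $\{|y|\geq6\}\subset\R^2$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:energy}
There is $C>0$ such that the solutions of \eqref{eq:linear} satisfy
\[
\|\zeta(\tau)\|_{L^2}\lesssim\eps^{-4}e^{C\eps\tau}\Big(\|\zeta(0)\|_{L^2}+\sup_{[0,\tau]}\|F\|_{L^2}\Big).
\]
\end{proposition}

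\begin{proof}
We begin by extending the velocity $\partial_\tau\Xa\circ\Xa^{-1}$ of the tube to $\cal M$. Write $\Def V$ for the symmetric part of $\nabla V$. In the tubular coordinates, the Euclidean metric is $\dd y^2+(1-\eps\kappa_*y_1)^2\dd z^2$. The coordinate field $\partial_\theta$ therefore has $|\Def\partial_\theta|\lesssim\eps|y|$. Since $\|\xi_*\|_8\lesssim\eps$, the velocity of the tube equals
\[
-\tfrac12\eps^2L\,e_3\times x+\partial_\theta+O(\eps)\quad\text{in }C^1 .
\]
We keep the rigid rotation everywhere, cut off $\partial_\theta$ at $|y|\sim r_3/\eps$, and extend the remainder with support in $\{|y|\leq3\}$. The cutoff creates a deformation of order one, but only where $\eps|y|$ is of order one. We obtain a $C^1$ field $V$ such that
\begin{equation}\label{eq:Def}
|\Def V|\lesssim\eps(1+|y|)\quad\text{for }|y|\leq r_3/\eps,\qquad\Def V=0\quad\text{elsewhere}.
\end{equation}

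Let $v=v[\zeta]$ and
\[
E(\tau):=\|v\|_{L^2}^2=\min_p\|\mu[\zeta]-\nabla p\|_{L^2}^2 .
\]
Let $\Phi_h$ be the flow of $V$ from time $\tau$ to time $\tau+h$, so that $\Phi_h\circ\Xa(\tau)=\Xa(\tau+h)$. By \eqref{eq:pull}, the one-form $\mu[\zeta]$ at time $\tau+h$ is the image under $\Phi_h$ of $\mu[\zeta]+h\mu[\partial_\tau\zeta]+o(h)$, evaluated at time $\tau$. If $p$ is the minimizer at time $\tau$, we use $p\circ\Phi_h^{-1}$ as a competitor at time $\tau+h$. Thus $E(\tau+h)$ is at most the squared norm of the image of the one-form $v+h\mu[\partial_\tau\zeta]+o(h)$. Changing variables gives
\[
\limsup_{h\downarrow0}\frac{E(\tau+h)-E(\tau)}h\leq2\int v\cdot\mu[\partial_\tau\zeta]+\int\big(|v|^2\diver V-2\,v\cdot(\Def V)v\big).
\]

By \eqref{eq:linear}, $\mu[\partial_\tau\zeta]=v\times\omega+\mu[F]$, and $v\cdot(v\times\omega)=0$. By \eqref{eq:Def} and Lemma~\ref{lem:decay}, the last integral is $O(\eps E)$. The upper derivative of $E$ is therefore at most $C\eps E+C\sqrt E\,\|F\|_{L^2}$, and
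\[
\sqrt{E(\tau)}\lesssim e^{C\eps\tau}\Big(\|\zeta(0)\|_{L^2}+\tau\sup_{[0,\tau]}\|F\|_{L^2}\Big).
\]
Since $\|B\zeta\|_{L^2}\lesssim\sqrt E$ and $\tau\leq\eps^{-2}$, one integration of \eqref{eq:linear} concludes the proof.
\end{proof}

The same estimate holds for derivatives tangent to the boundary of the tube. Set
\[
\cal N(\zeta):=\sum_{j\leq3}\big(\|\partial_\theta^j\zeta\|_{L^2}+\|\partial_z^j\zeta\|_{L^2}\big).
\]

\begin{corollary}\label{cor:tangential}
There is $C>0$ such that the solutions of \eqref{eq:linear} satisfy
\[
\cal N(\zeta(\tau))\leq\eps^{-C}e^{C\eps\tau}\Big(\|\zeta(0)\|_3+\sup_{[0,\tau]}\|F\|_3\Big).
\]
\end{corollary}

\begin{proof}
Let $Z$ be one of the fields $\partial_\theta$, $\partial_z$ on $\cal C$, and let $\mathfrak L_Z$ be the Lie derivative. Using $\mathfrak L_Z$ in the definition of $\cal N$ gives an equivalent norm. At a fixed time, we extend the image of $Z$ under $\Xa$ to a field $Y$ on $\cal M$, bounded in $C^5$. The field $Z$ is tangent to $\partial\cal C$ and preserves $\dd y_1\wedge\dd y_2$. Hence \eqref{eq:pull} gives $\mathfrak L_Y\mu[\zeta]=\mu[\mathfrak L_Z\zeta]$, with no boundary term.

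For a one-form $\mu$ with $\mu,\mathfrak L_Y\mu\in L^2$, we claim that
\begin{equation}\label{eq:comm}
\mathfrak L_Y\PP\mu=\PP\mathfrak L_Y\mu+(1-\PP)\big(S\,\PP\mu\big),\qquad S:=2\Def Y-(\diver Y)\,\mathrm{Id}.
\end{equation}
Indeed, $\mathfrak L_Y$ maps gradients to gradients, which identifies the divergence free part of the left-hand side. With $v=\PP\mu$, the field $\mathfrak L_Yv-Sv=Y\cdot\nabla v-v\cdot\nabla Y+v\diver Y$ is divergence free, which identifies the gradient part. The computation is justified by difference quotients along the flow of $Y$.

We iterate \eqref{eq:comm} and use $B\zeta=g^{-1}\Xa^*v[\zeta]$. For $j\leq3$ this gives
\[
\|\mathfrak L_Z^jB\zeta-B\mathfrak L_Z^j\zeta\|_{L^2}\lesssim\sum_{i<j}\|\mathfrak L_Z^i\zeta\|_{L^2}.
\]
Thus $\mathfrak L_Z^j\zeta$ solves \eqref{eq:linear} with a source that involves only $F$ and derivatives of $\zeta$ of lower order. The corollary follows from Proposition~\ref{prop:energy} by induction on $j$. Passing from $\|\cdot\|_3$ to a norm over one period costs a factor $O(\eps^{-1/2})$.
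\end{proof}

\section{Estimates in the transverse direction and nonlinear stability}\label{sec:transverse}

The remaining derivatives are recovered from the curl and the divergence, as is customary for free boundary problems \cite{CS}. In this section $\curl$ and $\diver$ are the flat operators on $\cal C$.

\begin{lemma}\label{lem:elliptic}
For periodic $\zeta$ and $\lambda\in(0,1]$,
\begin{gather}
\|\partial_z\zeta\|_2+\|\partial_\theta\zeta\|_2+\|\zeta\|_2\leq\lambda\|\zeta\|_3+C\lambda^{-2}\cal N(\zeta),\label{eq:interp}\\
\|\zeta\|_3\lesssim\|\curl\zeta\|_2+\|\diver\zeta\|_2+\cal N(\zeta).\label{eq:divcurl}
\end{gather}
\end{lemma}

\begin{proof}
Multiply $\zeta$ by a cutoff in $z$ that equals one on the window under consideration, and decompose the result into Fourier modes in $z$, or in $\theta$. For a mode $\hat\zeta$ of frequency $\nu$, interpolation gives
\[
(1+|\nu|)\|\hat\zeta\|_{H^2}\lesssim(1+|\nu|)\|\hat\zeta\|_{H^3}^{2/3}\|\hat\zeta\|_{L^2}^{1/3}\lesssim\lambda\|\hat\zeta\|_{H^3}+\lambda^{-2}(1+|\nu|)^3\|\hat\zeta\|_{L^2}.
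\]
Squaring and summing proves \eqref{eq:interp}.

For $|y|\geq1/2$, the radial derivative of $\zeta$ is a linear combination, with smooth coefficients, of $\curl\zeta$, $\diver\zeta$, $\partial_\theta\zeta$ and $\partial_z\zeta$. For $|y|\leq3/4$ we use interior elliptic regularity. Hence $\|\zeta\|_3$ is controlled by $\|\curl\zeta\|_2+\|\diver\zeta\|_2$ and the left-hand side of \eqref{eq:interp}. Taking $\lambda$ small gives \eqref{eq:divcurl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By Proposition~\ref{prop:BS}(i) with $k=3$, and by equivariance, $\UU$ has uniformly bounded first and second derivatives on a ball of fixed radius for $\|\cdot\|_3$ around each $\Xa(\tau)$. So \eqref{eq:ODE} has a unique solution, which continues as long as it stays in the balls of half that radius.

Let $\delta:=e^{-a/\eps}$ and $r:=\UU[\Xa]-\partial_\tau\Xa$, so that $\|r\|_7\leq\delta$. We write
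\[
X=\Xa+\nabla\Xa\,\zeta,\qquad\|\zeta(0)\|_3\lesssim\delta .
\]
Formula \eqref{eq:lin} says that
\[
D\UU[\Xa](\nabla\Xa\,\zeta)=\nabla\big(\UU[\Xa]\big)\zeta+\nabla\Xa\,B\zeta .
\]
This has two consequences. First,
\begin{equation}\label{eq:Bbound}
\|B\zeta\|_3\lesssim\|\zeta\|_3 .
\end{equation}
Second, $\zeta$ solves \eqref{eq:linear} with
\[
\nabla\Xa\,F=r+(\nabla r)\zeta+\Big(\UU[X]-\UU[\Xa]-D\UU[\Xa](X-\Xa)\Big).
\]
Let $\tau_*\leq\eps^{-2}$ be maximal such that $\|\zeta\|_3\leq\delta^{2/3}$ on $[0,\tau_*]$. On this interval $\|F\|_3\lesssim\delta$. In the following estimates, $C$ may increase from line to line.

\emph{Tangential derivatives.} Corollary~\ref{cor:tangential} gives
\begin{equation}\label{eq:N}
\cal N(\zeta(\tau))\leq\eps^{-C}e^{C\eps\tau}\delta .
\end{equation}

\emph{The divergence.} Since $v[\zeta]$ is divergence free, the Piola identity gives $\diver(JB\zeta)=0$. Since $u[\Xa]$ is divergence free, $\partial_\tau J=-J\operatorname{tr}\big((\nabla\Xa)^{-1}\nabla r\big)$. Hence
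\[
\|\partial_\tau\diver(J\zeta)\|_2=\big\|\diver\big(JF+(\partial_\tau J)\zeta\big)\big\|_2\lesssim\delta .
\]
We integrate in time and use \eqref{eq:metric} to find
\begin{equation}\label{eq:div}
\|\diver\zeta\|_2\lesssim\eps^{-2}\delta+\eps\|\zeta\|_3 .
\end{equation}

\emph{The curl.} The one-form $gB\zeta$ is the pull-back of $v[\zeta]$, which differs from $\mu[\zeta]$ by a gradient. By \eqref{eq:pull},
\[
\curl(gB\zeta)=2\curl(\zeta\times e_3)=2\big(\partial_z\zeta-e_3\diver\zeta\big).
\]
The only derivatives on the right are a tangential one and the divergence. By \eqref{eq:metric} and \eqref{eq:Bbound}, dropping $g$ on the left costs $O(\eps\|\zeta\|_3)$. We use \eqref{eq:interp} with $\lambda=\eps$, together with \eqref{eq:N} and \eqref{eq:div}, and obtain
\[
\|\partial_\tau\curl\zeta\|_2\lesssim\eps\|\zeta\|_3+\eps^{-C}e^{C\eps\tau}\delta .
\]

\emph{Conclusion.} We insert the three estimates into \eqref{eq:divcurl} and absorb the last term of \eqref{eq:div}. This gives
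\[
\|\zeta(\tau)\|_3\leq\eps^{-C}e^{C\eps\tau}\delta+C\eps\int_0^\tau\|\zeta\|_3\,\dd\tau' .
\]
By Gronwall's lemma, $\|\zeta(\tau)\|_3\leq\eps^{-C}e^{C\eps\tau}\delta$ on $[0,\tau_*]$, with $C$ independent of $\eps$. Set $t_0:=\min(1,a/(4C))$. For $\tau\leq t_0\eps^{-2}$ the last bound is at most $\eps^{-C}\delta^{3/4}$, which is less than $\frac12\delta^{2/3}$ for small $\eps$. Hence $\tau_*\geq t_0\eps^{-2}$, and $\|X-\Xa\|_3\lesssim\delta^{2/3}$ up to that time. This proves Theorem~\ref{thm:stab} and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:potential}}\label{app}

Let $\cal O'\Subset\cal O''$ be two balls with $\cal O\Subset\cal O'$. Denote by $\cal H^j$ the space of functions on $\cal O''$ that belong to $H^j(\cal O)$ and to $H^j(\cal O''\setminus\overline{\cal O})$. It is an algebra for $j\geq2$. We use the regularity theorem for the transmission problem, see \cite[Chapter 4]{McLean}, in the following form. The operator $\nabla\Delta^{-1}$ is bounded from the elements of $\cal H^{k-1}$ supported in $\overline{\cal O'}$ to $\cal H^k\cap H^1(\cal O'')$.

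With a fixed linear extension operator, we extend $\Phi-\id$ to an element of $H^k(\R^3)$ supported in $\cal O'$. Let $\Phi$ be real and close to the identity, so that it is a $C^1$ diffeomorphism of $\R^3$. We extend $g$ by zero. The field $w(x)=\int_{\cal O}G(x-\Phi(x'))g(x')\,\dd x'$ belongs to $H^1_{\rm loc}$, tends to zero at infinity, and satisfies
\[
\curl w=0,\qquad(\diver w)\circ\Phi=\frac{4\pi g}{\det\nabla\Phi}.
\]
Let $v=w\circ\Phi$. Since $(\nabla w)\circ\Phi=\nabla v\,(\nabla\Phi)^{-1}$, we get
\[
\diver v=\frac{4\pi g}{\det\nabla\Phi}+B_1(\Phi)\nabla v,\qquad\curl v=B_2(\Phi)\nabla v .
\]
The coefficients $B_i(\Phi)$ are linear in $(\nabla\Phi)^{-1}-\mathrm{Id}$. They are supported in $\cal O'$, vanish for $\Phi=\id$, and are holomorphic functions of $\Phi$ with values in $H^{k-1}$. The identity $\Delta=\nabla\diver-\curl\curl$ yields
\[
v=\nabla\Delta^{-1}\Big(\frac{4\pi g}{\det\nabla\Phi}\Big)+\nabla\Delta^{-1}\big(B_1(\Phi)\nabla v\big)-\curl\Delta^{-1}\big(B_2(\Phi)\nabla v\big).
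\]

For complex $\Phi$ in a small ball, the last two terms define an operator on $v$ of norm at most $1/2$, both in $H^1(\cal O'')$ and in $\cal H^k\cap H^1(\cal O'')$. The Neumann series gives a solution in the latter space. It is linear and bounded in $g\in H^{k-1}(\cal O)$, and holomorphic in $\Phi$. For real $\Phi$ it coincides with $w\circ\Phi$, by uniqueness in $H^1(\cal O'')$. Its restriction to $\cal O$ is the required extension of $T(\Phi)g$.

Finally, $v$ is continuous and piecewise $C^1$ on $\cal O''$, because $k\geq3$. Outside $\overline{\cal O'}$, the field $w$ is harmonic and decays. Hence $w$ is Lipschitz on $\R^3$. \qed

\end{document}
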